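# Lattice points in balls for almost every lattice: nearly the conjectured exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** Götze conjectured that, for almost every lattice in $\mathbb R^d$, the lattice point remainder for the ball of radius $R$ is $O(R^{(d-1)/2+\varepsilon})$. For $d\ge4$ the best known exponent has been $d/2$, due to W. Schmidt (1960). We obtain the exponent $\frac{d-1}2+\exp(-d^{1/4})$ for all large $d$. We also improve the known exponent in every dimension, reaching $3/5$ in the plane and $9/8$ in dimension three.

## 1. Introduction

For a convex body $\Omega\subset\mathbb R^d$ and a unimodular lattice $\Lambda$, put
$$D_\Omega(\Lambda,R)=\#(\Lambda\cap R\Omega)-R^d\operatorname{vol}\Omega .$$
We write $D(\Lambda,R)$ when $\Omega$ is the unit ball. This is also the remainder for integer points in an ellipsoid, and the remainder in Weyl's law for a flat torus. "Almost every" refers to Haar measure on $\mathrm{SL}_d(\mathbb R)/\mathrm{SL}_d(\mathbb Z)$.

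The first question raised by Björklund and Gorodnik [2] is how fast such discrepancies grow for generic $\Lambda$. For the ball, every lattice satisfies $D(\Lambda,R)\ne o(R^{(d-1)/2})$ (Landau; see the survey [12]). Götze [7] conjectured that almost every lattice satisfies
$$D(\Lambda,R)=O(R^{(d-1)/2+\varepsilon});$$
see also [14].

**Previous results.** To my knowledge, the best upper bounds were the following.

- Schmidt [18] proved $O(R^{d/2+\varepsilon})$ for almost every lattice. Jarník had obtained this exponent for almost all diagonal forms when $d\ge4$ (see [12]).
- For every lattice, the exponent $131/208$ is admissible for $d=2$ (Huxley [11]), $231/158$ for $d=3$ (Guo [9]), and $d-2$ for $d\ge5$ (Götze [8]). For $\mathbb Z^2$, Huxley's exponent has been lowered in [15] and in recent preprints, for instance to $293/470=0.623\ldots$ in [21].
- The conjectured bound holds in mean square over families of lattices [10, 14]. Consequently it holds almost surely along any fixed exponentially growing sequence of radii (Kelmer [14]).

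**New results.** The bounds below hold for all radii $R\ge1$.

**Theorem 1.** *There is $d_0$ such that, for $d\ge d_0$ and almost every $\Lambda$,*
$$D(\Lambda,R)=O_\Lambda\big(R^{\frac{d-1}2+\exp(-d^{1/4})}\big).$$

The gap between the upper and lower exponents, previously $1/2$, thus tends to zero faster than any power of $d$.

**Theorem 2.** *(a) For $2\le d\le6$, almost every $\Lambda$ satisfies $D(\Lambda,R)=O_{\Lambda,\varepsilon}(R^{\theta_d+\varepsilon})$, with $\theta_d$ as follows.*

| $d$ | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|
| previous | $131/208$ | $231/158$ | $2$ | $5/2$ | $3$ |
| $\theta_d$ | $3/5$ | $9/8$ | $16/9$ | $15/7$ | $45/17$ |
| conjectured | $1/2$ | $1$ | $3/2$ | $2$ | $5/2$ |

*(b) Let $d\ge5$, and let $p$ be the largest even integer less than $d$. Suppose that $\Omega$ contains $0$ in its interior and has smooth boundary of positive Gaussian curvature. Then almost every $\Lambda$ satisfies*
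$$D_\Omega(\Lambda,R)=O_{\Lambda,\varepsilon}\big(R^{\frac{d-1}2+\frac{d-1}{dp-2}+\varepsilon}\big).$$

We do not prove the conjecture itself. The loss in Theorem 1 comes entirely from dual lattice vectors of length at most $R^{2\exp(-d^{1/4})}$. All higher frequencies are shown to obey the conjectured bound.

**The main estimate.** Write $e(x)=e^{2\pi ix}$. Let $\mathcal P$ be the space of real polynomials of degree at most $2$ on $\mathbb R^{d-1}$, and let $\mathcal P_+$ consist of those that are positive on $[0,1]^{d-1}$. For $K\ge1$, a $1/K$-separated set $Z\subset[1,2]\times[0,1]^{d-1}$ and coefficients $|a_{\lambda,y}|\le1$, put
$$S(q)=\sum_{(\lambda,y)\in Z}a_{\lambda,y}\,e\big(\tau\lambda\sqrt{q(y)}\big),\qquad q\in\mathcal P_+ .\tag{1}$$
This sum has $O(K^d)$ terms. We say that $\mathbf M(k,\kappa)$ holds if, for every compact $\mathcal K\subset\mathcal P_+$, all such sums with $\tau\ge K^\kappa$ satisfy
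$$\|S\|_{L^{2k}(\mathcal K)}\ll K^{d/2}.$$

**Theorem 3.** *If $d$ is large, then $\mathbf M(k,k-1)$ holds for all integers $k$ with $d/3\le k\le\exp(d^{1/4})$.*

This is square-root cancellation in moments whose order far exceeds the number $d(d+1)/2$ of parameters being averaged. A broad–narrow argument in the style of Bourgain and Guth [5] reduces it to frequencies in general position (§5). We then assign a rank to each phase in the expanded moment. Phases of high rank have small oscillatory integrals, and phases of low rank are few (§§6–7).

Implied constants may depend on $d$, $\Omega$, $\varepsilon$, the order of the moment and fixed compact sets. They never depend on $R,T,K,\tau,Z$ or the coefficients.

## 2. Reduction to moments

It suffices to treat $\Lambda=g\mathbb Z^d$ with $g$ in a compact set $\mathcal G\subset \mathrm{SL}_d(\mathbb R)$. For bodies $\Omega$ as in Theorem 2(b), in any dimension, we have the classical bound
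$$|\hat\chi_\Omega(\xi)|+|\nabla\hat\chi_\Omega(\xi)|\ll|\xi|^{-(d+1)/2}.$$

Let $T$ be a large power of $2$, and let $T^{1/2}\le H\le T^{d-1}$. Fix a Schwartz function $\varphi\ge0$ of integral $1$ with $\hat\varphi$ compactly supported. Fix a real even $w\in C_c^\infty(\mathbb R^d\setminus0)$ with $\sum_{K\in2^{\mathbb Z}}w(\xi/K)=1$ for $\xi\neq0$. Define $f=f_{K,R}$ by
$$\hat f(\xi)=\hat\chi_{R\Omega}(\xi)\,\hat\varphi(\xi/H)\,w(\xi/K),$$
and put
$$D_K(\Lambda,R)=\sum_{z\in\Lambda}f(z)=\sum_{\xi\in\Lambda^*}\hat f(\xi),\qquad D_K^*(\Lambda)=T^{-\frac{d-1}2}\sup_{T/2\le R\le3T}|D_K(\Lambda,R)|.$$
These vanish unless $1\ll K\ll H$.

Up to negligible tails, $\chi_{R\Omega}$ lies between the convolutions of $\chi_{(R\pm T^\varepsilon/H)\Omega}$ with $H^d\varphi(H\,\cdot)$. Poisson summation therefore gives
$$\sup_{T\le R\le2T}|D_\Omega(\Lambda,R)|\ll T^{\frac{d-1}2}\sum_KD_K^*(\Lambda)+T^{d-1+\varepsilon}H^{-1}.\tag{2}$$
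Trivially,
$$D_K^*\ll K^{(d-1)/2}.\tag{3}$$
So we may assume $K\ge2$. Put $\tau=TK$.

Suppose that, in $L^p(\mathcal G\times[T/2,3T],\,dg\,dR/T)$, we have
$$\|D_K\|_p+K^{-1}\|\partial_RD_K\|_p\ll A\,T^{\frac{d-1}2}K^{-1/2}\tag{4}$$
for some $A=A(T,K)$. The inequality $\sup_I|G|^p\le|I|^{-1}\int_I|G|^p+p\int_I|G|^{p-1}|G'|$ gives $\|D_K^*\|_p\ll AK^{-1/2}\tau^{1/p}$. There are $O(\log T)$ values of $K$ for each $T$. By Markov's inequality and the Borel–Cantelli lemma, almost every $\Lambda$ then satisfies
$$D_K^*(\Lambda)\ll_\Lambda T^\varepsilon A\,K^{-1/2}\tau^{1/p}\tag{5}$$
for all pairs $(T,K)$ for which (4) holds.

**For the ball, (4) follows from the bound $\|S\|_{L^p(\mathcal K)}\ll AK^{d/2}$ for the sums (1).** Indeed, in this case
$$\hat\chi_\Omega(\xi)=|\xi|^{-(d+1)/2}\sum_\pm b_\pm(|\xi|)e(\pm|\xi|)\qquad(|\xi|\ge1),$$
where $b_\pm$ are symbols of order $0$. Put $Q(z)=(R/T)^2|(g^{\top})^{-1}z|^2$. Both $D_K$ and $K^{-1}\partial_RD_K$ have the form
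$$T^{\frac{d-1}2}K^{-\frac{d+1}2}\sum_\pm\sum_{n\in\mathbb Z^d,\ |n|\asymp K}W_\pm(g,R/T,n/K)\,e\big(\pm\tau\sqrt{Q(n/K)}\big),$$
where $W_\pm$ and their derivatives are uniformly bounded. A Fourier expansion in $(g,R/T)$ replaces $W_\pm$ by bounded coefficients depending only on $n$. The image of $dg\,dR/T$ under $(g,R)\mapsto Q$ has bounded density and compact support in the cone of positive definite forms.

Finally, cover the range of $n/K$ by finitely many invertible linear images of $\{\lambda(1,y):\lambda\in[1,2],\,y\in[0,1]^{d-1}\}$. In each of these coordinate systems put $q(y)=Q(1,y)$. We obtain $O(1)$ sums of the form (1). Their sets $Z$ are of *lattice type*: the points $\lambda(1,y)$ lie in $K^{-1}$ times a fixed lattice.

Besides Theorem 3, we use the following two estimates.

**Proposition 4.** *If $p<d$ is a positive even integer, then (4) holds with $A=1$.*

**Proposition 5.** *If $d\ge2$, $\tau\ge K$ and $Z$ is of lattice type, then*
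$$\|S\|_{L^6(\mathcal K)}\ll\tau^\varepsilon K^{d/2}\big(1+K^d\tau^{-(d-1)/2}\big)^{1/3}.$$

**Proof of Theorem 1.** Take $H=T^{d-1}$ and $k_0=\lfloor\exp(d^{1/4})\rfloor$. Write $\tau=K^\kappa$ and put $k=\min(\lceil\kappa\rceil,k_0)$. Then (5) holds with $p=2k$ and $A=1$. This follows from Proposition 4 if $2k<d$, and from Theorem 3 otherwise.

The quantity $K^{-1/2}\tau^{1/(2k)}$ is at most $1$ if $\kappa\le k_0$, and at most $T^{1/(2k_0)}$ otherwise. Since $1/(2k_0)<\exp(-d^{1/4})$, the theorem follows from (2). ∎

**Proof of Theorem 2.** Write $K=T^a$, and ignore factors $T^\varepsilon$. The bound (3) has exponent $(d-1)a/2$, and (5) with $A=1$ has exponent $(1+a)/p-a/2$. For $p\ge2$,
$$\min\Big(\frac{(d-1)a}2,\ \frac{1+a}p-\frac a2\Big)\le\frac{d-1}{dp-2}.\tag{6}$$
With $H=T^{d-1}$, Proposition 4 now gives (b).

For (a), Proposition 5 and (5) give the exponent
$$\max\Big(\frac{1-2a}6,\ \frac{(d-1)a-(d-2)}6\Big).$$
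For $a\le\frac{d-1}{d+1}$ the first entry is the larger one, and (6) applies with $p=6$. For $d=2,\dots,6$ it gives $\frac1{10},\frac18,\frac3{22},\frac17,\frac5{34}$.

It remains to treat larger $a$. For $d=2,3,4$ take $H=T^{1/2},T^{7/8},T^{11/9}$ respectively. The second entry is then at most $\frac1{12},\frac18,\frac5{18}$, and the last term of (2) has exponent $\frac12,\frac98,\frac{16}9$. For $d=5,6$ take $H=T^{d-1}$ and use Proposition 4 with $p=4$. It gives $(1-a)/4\le\frac1{12}$ for $a\ge\frac23$. ∎

## 3. Moments below the dimension

We prove Proposition 4. Let $p=2k$ and $M=T^{d-1}/K\gg1$. The real function $f$ is the convolution of $\chi_{R\Omega}$ with a Schwartz kernel of width $1/K$ and integral zero. It therefore decays rapidly at distance more than $1/K$ from $\partial(R\Omega)$. Hence
$$\|f\|_\infty\ll1,\quad\|f\|_1\ll M,\quad\|\hat f\|_\infty\ll(M/K^d)^{1/2},\quad\|\hat f\|_1\ll(MK^d)^{1/2}.$$
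The function $K^{-1}\partial_Rf$ satisfies the same bounds, so it suffices to treat $f$.

We use the Siegel–Rogers formula [17]: for $r<d$, the mean over $\Lambda$ of the sum of a function over linearly independent $r$-tuples of lattice vectors equals its integral over $(\mathbb R^d)^r$.

The row space of a $d\times p$ matrix with columns in $\Lambda$ is a rational subspace $V\subset\mathbb R^p$, say of dimension $r$. Let the rows of $B_V$ form a basis of $V\cap\mathbb Z^p$. The matrix is then uniquely $xB_V$, where $x$ is an independent $r$-tuple in $\Lambda$. Writing $h(V)$ for the covolume of $V\cap\mathbb Z^p$, we obtain
$$\int D_K^p\,d\Lambda=\sum_Vh(V)^{-d}I(V),\qquad I(V)=\int_{\mathbb R^d\otimes V}f^{\otimes p}=\int_{\mathbb R^d\otimes V^\perp}\hat f^{\otimes p}.$$
The last two integrals use Euclidean measure, and they agree by Fourier inversion.

There are $O(Y^p)$ subspaces with $h(V)\le Y$, by [19]. Hence $\sum_Vh(V)^{-d}<\infty$, which also justifies the rearrangement.

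By Cauchy–Binet, some $r$ of the $p$ coordinates parametrize $V$ with bounded Jacobian. The analogous statement holds for $V^\perp$. If $r\le k$, this gives
$$|I(V)|\ll\|f\|_1^r\|f\|_\infty^{p-r}\ll M^k.$$
If $r>k$, it gives
$$|I(V)|\ll\|\hat f\|_1^{p-r}\|\hat f\|_\infty^r\ll M^kK^{d(k-r)}\le M^k .$$
So $\int D_K^p\,d\Lambda\ll M^k$ for each $R$, which proves (4). ∎

## 4. The sixth moment

We prove Proposition 5. The Bourgain–Demeter theorem for the cone [4, Theorem 1.2] states the following. Let $I_j\subset[-1,1]$ be disjoint intervals of length $\ell$. If $\hat F_j$ is supported in the $\ell^2$-neighbourhood of $\{\lambda(1,y,y^2):\lambda\in[1,2],\,y\in I_j\}$, then
$$\Big\|\sum_j F_j\Big\|_6^2\ll\ell^{-\varepsilon}\sum_j\|F_j\|_6^2.$$
Apply it in each coordinate $y_i$ in turn, using Fubini and Minkowski. This gives the same inequality for the cone $\{\lambda(y^\beta)_{|\beta|\le2}\}$, with $y\in[-1,1]^{d-1}$ divided into cubes of side $\ell$.

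We transfer this to (1) by the iteration of Pramanik and Seeger [16]. Let $S_\theta$ be the part of $S$ with $y\in\theta$, and let $Z_\theta$ be its index set. Let $\theta$ be a cube of side $\ell$ and centre $y_0$. Divide it into cubes $\theta'$ of side $\ell'\ge\max(\ell^{3/2},\tau^{-1/2+\varepsilon})$, and write
$$\sqrt{q(y_0+y)}=\sum_{|\beta|\le2}u_\beta y^\beta+r(u,y).$$
The Taylor coefficients $u$ are smooth coordinates on $\mathcal P_+$. Every $u$-derivative of $r$ is $O(\ell^3)$ for $y_0+y\in\theta$.

Let $\psi$ be a bump function adapted to a $u$-ball of radius $\rho=(\tau\ell'^2)^{-1}\le\tau^{-2\varepsilon}$. Since $\tau\ell^3\le1/\rho$, the function $\psi\,e(\tau\lambda r)$ is adapted to the same ball. Thus, for any $\eta>0$, the Fourier transform of $\psi S_{\theta'}$ is negligible outside the $\tau^{1+\eta}\ell'^2$-neighbourhood of $\tau$ times the corresponding piece of the cone.

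Apply decoupling, sum sixth powers over a boundedly overlapping family of such balls, and use Minkowski's inequality. We get
$$\|S_\theta\|_{L^6(\mathcal K)}^2\ll\tau^{O(\eta)}\sum_{\theta'}\|S_{\theta'}\|^2_{L^6(\mathcal K^+)}+\tau^{-10d},$$
where $\mathcal K^+$ is an $O(\tau^{-2\varepsilon})$-neighbourhood of $\mathcal K$. After $O_\varepsilon(1)$ steps we pass from side $\tau^{-\varepsilon}$ to side $\tau^{-1/2+\varepsilon}$. Use Cauchy–Schwarz at both ends and take $\eta$ small. This gives
$$\|S\|^2_{L^6(\mathcal K)}\ll\tau^{O(\varepsilon)}\sum_\theta\|S_\theta\|^2_{L^6(\mathcal K')}+1,$$
where now the cubes $\theta$ have side $\asymp\tau^{-1/2}$ and $\mathcal K'\subset\mathcal P_+$ is a fixed compact set.

The difference of the functions $\lambda\sqrt{q(y)}$ attached to $x,x'\in Z$ has gradient of size $\asymp|x-x'|$ and higher derivatives $O(|x-x'|)$. Since $\tau\ge K$, integration by parts gives $\|S_\theta\|_2^2\ll|Z_\theta|$. Hence $\|S_\theta\|_6^6\ll|Z_\theta|^5$, and Hölder's inequality gives
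$$\sum_\theta\|S_\theta\|_6^2\ll K^{d/3}\Big(\sum_\theta|Z_\theta|^2\Big)^{2/3}.$$

The last sum is bounded by the number of pairs $n,n'\in\mathbb Z^d$ of size $\asymp K$ that make an angle $O(\tau^{-1/2})$. We may assume $|n_1|,|n_1'|\asymp K$. For all $i$ we have $|n_1n_i'-n_1'n_i|\ll Y:=K^2\tau^{-1/2}$. If $\gcd(n_1,n_1')=j$, there are $O(j+Y)$ choices for each pair $(n_i,n_i')$. Therefore
$$\sum_\theta|Z_\theta|^2\ll\sum_{j\ll K}(K/j)^2(j+Y)^{d-1}\ll K^d\log(2K)+K^{2d}\tau^{-(d-1)/2}.$$
The proposition follows. ∎

## 5. High moments: reduction to a local count

Put $\hat y=(1,y)\in\mathbb R^d$. For vectors $a,b$, let $ab$ denote the symmetric matrix $\frac12(ab^\top+ba^\top)$. We identify $\mathcal P$ with the symmetric matrices, and with the quadratic forms on $\mathbb R^d$, by $q(y)=\langle q,\hat y^2\rangle$.

We use two standard facts.

**(F1)** A semialgebraic subset of a fixed ball, of dimension $j$, is covered by $O(\eta^{-j})$ balls of radius $\eta\le1$. The constant depends only on the ball and on the number and degrees of the defining polynomials [20, Chapter 5].

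**(F2)** Let $\Phi_\omega$ be a smooth family of smooth maps, and suppose that $d\Phi_{\omega_0}(u_0)$ has kernel of dimension $j$. Then there is a neighbourhood of $u_0$ in which, uniformly for $\omega$ near $\omega_0$, the preimage of any ball of radius $O(1/K)$ is covered by $O(K^j)$ balls of radius $1/K$. If $j=0$, the preimage has diameter $O(1/K)$.

To prove (F2), note that $\Phi_\omega$, together with the projection onto the kernel, is uniformly bi-Lipschitz near $u_0$.

Fix $d\ge6$, $k\ge3$, $\kappa\ge5$, a positive integer $v\le d/3$, and a nonzero polynomial $P$ on $(\mathbb R^v)^k$. Call $(y_1,\dots,y_k)$ *good* if $P(\pi\hat y_1,\dots,\pi\hat y_k)\ne0$ for some linear map $\pi:\mathbb R^d\to\mathbb R^v$.

Put $\delta=K^{-(\kappa-1)/2}\le K^{-2}$. For tuples $x=(\lambda_l,y_l)_{l\le k}$ and $x'=(\lambda_l',y_l')_{l\le k}$, and a ball $B\subset\mathcal P$, put
$$\phi_{x,x'}(q)=\sum_{l=1}^k\Big(\lambda_l\sqrt{q(y_l)}-\lambda_l'\sqrt{q(y_l')}\Big),\qquad\mu_B(x,x')=\frac{|\{q\in B:|\nabla\phi_{x,x'}(q)|\le\delta\}|}{|B|}.$$

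**Proposition 6.** *Suppose that the following holds for every $q^0\in\mathcal P_+$ and every $x^0\in([1,2]\times[0,1]^{d-1})^k$ with $(y_l^0)$ good. There are neighbourhoods $U$ of $q^0$ and $U_l$ of $x_l^0$ such that*
$$\sum_{x'\in Z_1\times\dots\times Z_k}\mu_B(x,x')\ll1,\tag{7}$$
*uniformly for large $K$, $1/K$-separated sets $Z_l\subset U_l$, tuples $x\in\prod U_l$, and balls $B\subset U$ of radius $K^{-2}$. Then $\mathbf M(k,\kappa)$ holds.*

**Proof.** We may assume that $K$ is large.

*Step 1: a multilinear estimate.* In the situation of (7), let $S_l$ be a sum (1) over $Z_l$. Expand $\prod_l|S_l|^2$ and integrate against a bump function adapted to $B$. In each term, use a smooth cutoff in $\nabla\phi/\delta$ to split off a part supported where $|\nabla\phi|\le\delta$. On the remaining part, each integration by parts gains a factor $(\tau\delta^2)^{-1}\le1/K$, so its contribution is negligible. By (7),
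$$\int_{\frac12B}\prod_l|S_l|^2\ll|B|\prod_l|Z_l|.\tag{8}$$

*Step 2: large sets contain good tuples.* There is an integer $C_1$ with the following property. If $Y\subset[0,1]^{d-1}$ meets at least $A=C_1L^{v-1}$ of the closed grid cubes of side $1/L$, then $Y^k$ contains a good tuple.

Indeed, let $V$ be the common real zero set of all polynomials of degree at most $\deg P$ that vanish on $Y$. If $C_1$ is large, (F1) gives $\dim V\ge v$. So some coordinate projection $\pi$ maps $V$ onto a subset of $\mathbb R^v$ with nonempty interior. If $P(\pi y_1,\dots,\pi y_k)$ vanished on $Y^k$, then, treating one variable at a time, it would vanish on $V^k$. This would force $P=0$.

*Step 3: the broad part.* Fix $L=(2C_1)^2$. Let $\operatorname{Br}S(q)$ be the $A$-th largest of the numbers $|S_\theta(q)|$, where $\theta$ runs over the grid cubes of side $1/L$. Then
$$|S|\le A\max_\theta|S_\theta|+L^{d-1}\operatorname{Br}S.\tag{9}$$
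We claim that, for balls $B$ of radius $K^{-2}$ centred in a given compact set $\mathcal K'\subset\mathcal P_+$,
$$\int_{\frac12B}(\operatorname{Br}S)^{2k}\ll|B|\,|Z|^k.\tag{10}$$

It suffices to bound $\min_{\theta\in\Theta}|S_\theta|$ for a fixed set $\Theta$ of $A$ cubes. By Step 2, every point of the compact space $\mathcal K'\times\prod_{\theta\in\Theta}([1,2]\times\bar\theta)$ has a neighbourhood on which (8) applies to some $k$ of the factors.

Divide each $[1,2]\times\theta$ into $O(1)$ boxes, much smaller than a Lebesgue number of this cover. By the triangle inequality,
$$\min_{\theta\in\Theta}|S_\theta|\ll\max_{(\sigma_\theta)}\min_{\theta\in\Theta}|S_{\sigma_\theta}|,$$
where the maximum is over the choices of one box $\sigma_\theta$ for each $\theta$. For each choice, the $2k$-th power of the minimum is at most a product to which (8) applies. This proves (10).

*Step 4: rescaling and iteration.* Let $\theta=y_0+\ell[0,1]^{d-1}$ be a subcube with $\ell\ge1/K$, and put $(\mathcal Rq)(y)=q(y_0+\ell y)$. As a function of $\mathcal Rq$, the sum $S_\theta$ again has the form (1), with a $1/K$-separated index set.

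The sets $\mathcal R\mathcal K$ lie in one compact set $\mathcal K'\subset\mathcal P_+$. Since $\|\mathcal R^{-1}\|\ll K^2$, the $K^{-2}$-neighbourhood of $\mathcal R\mathcal K$ has measure $O(|\det\mathcal R|)$. Summing (10) over a boundedly overlapping cover and changing variables, we get
$$\|\operatorname{Br}S_\theta\|_{L^{2k}(\mathcal K)}\ll|Z_\theta|^{1/2}\ll(K^d\ell^{d-1})^{1/2}.$$

Iterate (9) $I$ times, where $L^I\le K<L^{I+1}$. The final sums have $O(K)$ terms each. Bound each maximum of broad parts by an $\ell^{2k}$ sum. This gives
$$\|S\|_{L^{2k}(\mathcal K)}\ll K^{d/2}\sum_{i<I}\Big(A\,L^{\frac{d-1}{2k}-\frac{d-1}2}\Big)^i+A^IK.$$
Since $k\ge3$ and $v\le d/3$, the ratio of the series is at most $C_1L^{-2/3}\le\frac12$. Also $A^IK\le K^{v+1}\le K^{d/2}$. ∎

In the next two sections we verify (7). The neighbourhoods $U,U_l$ will be shrunk finitely many times, independently of $K$. The centre of $B$ is denoted by $q_*$.

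## 6. Second derivatives

**Proposition 7.** *Let $t=\lfloor d/6\rfloor\ge96$ and $2t\le k\le t^2/16$. Then $\mathbf M(k,k-1)$ holds.*

**Proof.** Consider the following condition on vectors $z_1,\dots,z_k$.

**(G)** For every $J\subset\{1,\dots,k\}$ with $|J|\le t$, the vectors $z_l$ with $l\in J$ are linearly independent. Moreover, in the quotient by their span, the images of the other $z_l$ have linearly independent squares.

Since $k\le t(t+1)/2$, generic tuples in $\mathbb R^{2t}$ satisfy (G). Take $v=2t$, and let $P$ be a nonzero polynomial whose nonvanishing implies (G). If a linear image of a tuple satisfies (G), then so does the tuple. So in verifying (7) we may assume that $(\hat y_l^0)$ satisfies (G). Here $\delta^2=K^{2-k}$.

Fix $x$. The spaces $\Sigma=\operatorname{span}(\hat y_l^2)$ and $\Sigma'=\operatorname{span}(\hat y_l'^2)$ have dimension $k$, and the displayed bases are uniformly well conditioned. Let $r=r(x')$ be the number of principal angles between $\Sigma$ and $\Sigma'$ whose sine is at least $1/K$.

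*Step 1: decay in terms of $r$.* There are $r$-dimensional spaces $W\subset\Sigma^\perp$ and $W'\subset\Sigma'^\perp$ such that
$$\sum_lX(y_l')^2\gg K^{-2}|X|^2\quad(X\in W),\qquad\sum_lX'(y_l)^2\gg K^{-2}|X'|^2\quad(X'\in W').$$
The Hessian of $\phi=\phi_{x,x'}$ is
$$\phi''(q)[X,X]=\tfrac14\sum_l\Big(\lambda_l'q(y_l')^{-3/2}X(y_l')^2-\lambda_lq(y_l)^{-3/2}X(y_l)^2\Big).$$
Hence, throughout $B$, for $X\in W$ and $X'\in W'$,
$$\phi''[X+X',X-X']=\phi''[X,X]-\phi''[X',X']\gg K^{-2}(|X|^2+|X'|^2).$$
In particular $W\cap W'=0$.

Suppose that $|\nabla\phi|\le\delta$ at two points $q$ and $q+X+X'$ of $B$. Integrating along the segment between them gives $|X|+|X'|\ll\delta K^2$. By Fubini's theorem along $W\oplus W'$,
$$\mu_B(x,x')\ll(\delta K^4)^{2r}=K^{-r(k-10)}.$$

It remains to show that there are $O(K^{r(k-10)})$ tuples $x'$ with a given $r$ and $\mu_B(x,x')\ne0$. Put $\zeta_l=\lambda_l^{1/2}q_*(y_l)^{-1/4}\hat y_l$, and define $\zeta_l'$ likewise. These are local coordinates for $x_l$ and $x_l'$. If $\mu_B(x,x')\neq0$, then
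$$\sum_l\zeta_l^2-\sum_l\zeta_l'^2=2\nabla\phi(q_*)=O(K^{-2}).\tag{11}$$

*Step 2: a dimension inequality.* Let $p_x(y)$ be the orthogonal projection of $\hat y^2$ to $\Sigma^\perp$. By (G), the differential of $p_{x^0}$ at $y_l^0$ is injective. Its image $T_l$ is the projection of $\hat y_l^0\,\mathbb R^d$. We claim that, for every subspace $E$ and every $J$ with $|J|\le t$,
$$\sum_{l\in J}\dim(E\cap T_l)\le2\dim E.\tag{12}$$

Extend the vectors $e_l=\hat y_l^0$, $l\in J$, to a basis $(e_j)$ of $\mathbb R^d$. By (G), the distinct products $e_le_j$ with $l\in J$ and $j\ne l$ have linearly independent projections. Those containing $e_l$ span $T_l$.

Order these products. The dimension of a subspace of their span equals the number of products that occur as leading terms of its elements. A leading product of $E\cap T_l$ contains $e_l$, and it is a leading product of $\sum_{i\in J}(E\cap T_i)$. Each product contains at most two of the $e_l$. This proves (12).

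Apply (F2) to $y\mapsto\operatorname{proj}_{E^\perp}p_x(y)$, with parameters $(E,x)$, and take a finite subcover of each Grassmannian. After shrinking the $U_l$, we obtain the following statement.

$(*)$ For every $E$ with $\dim E\le r$ there are integers $j_l\ge0$, with $\sum_{l\in J}j_l\le2r$ whenever $|J|\le t$, such that the set of $y$ occurring in $U_l$ with $\operatorname{dist}(p_x(y),E)\ll1/K$ is covered by $O(K^{j_l})$ balls of radius $1/K$. If $j_l=0$, this set lies within $O(1/K)$ of $y_l$.

The last assertion uses $p_x(y_l)=0$.

By the definition of $r$, all the vectors $p_x(y_l')$ lie within $O(1/K)$ of an $r$-dimensional space. Project them to that space, and choose among the projections a basis of their span of maximal volume. The other projections are combinations of this basis with coefficients at most $1$ in absolute value. So there is a set $I$ with $|I|=r$ such that
$$\operatorname{dist}(p_x(y_l'),E)\ll1/K\ \text{ for all }l,\qquad E=\operatorname{span}\{p_x(y_i'):i\in I\}.\tag{13}$$

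We need one more computation. For $|J|\le t$, consider the map
$$\Phi_J:\ x'\longmapsto\Big(\sum_l\zeta_l'^2,\ (y_l')_{l\notin J}\Big).$$
A vector in the kernel of its differential at $x^0$ satisfies $\dot\zeta_l=\gamma_l\zeta_l$ for $l\notin J$, and
$$\sum_{l\in J}\zeta_l\dot\zeta_l+\sum_{l\notin J}\gamma_l\zeta_l^2=0.$$
By (G), all the $\gamma_l$ vanish, and $\dot\zeta_l=\sum_{j\in J}\omega_{lj}\zeta_j$ for $l\in J$, with $\omega$ antisymmetric. The kernel therefore has dimension $\binom{|J|}2$.

*Step 3: the count when $2r<t$.* Apply $(*)$ to the space $E$ in (13). At most $2r$ indices have $j_l>0$, since any $2r+1\le t$ such indices would violate $(*)$. Thus $y_l'=y_l+O(1/K)$ for all $l$ outside a set $J$ with $|J|\le2r$.

There are $O(1)$ choices of $J$. For each, (11) shows that $\Phi_J(x')=\Phi_J(x)+O(1/K)$. By (F2), the number of tuples $x'$ is
$$\ll K^{r(2r-1)}\le K^{rt}\le K^{r(k-10)}.$$

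*Step 4: the count when $2r\ge t$.* Let $Y,Y'$ be the $d\times k$ matrices with columns $\zeta_l,\zeta_l'$. By (11), $YY^\top-Y'Y'^\top=O(K^{-2})$. It follows that
$$Y'=Y\mathcal O+O(1/K)\quad\text{for some orthogonal }k\times k\text{ matrix }\mathcal O.$$
For $k\ge d$, this follows from the polar decomposition and the $\frac12$-Hölder continuity of the matrix square root. For $k<d$, first project $Y'$ to a $k$-dimensional space containing the range of $Y$. This changes $Y'$ by $O(1/K)$ and reduces to the square case.

There are $O(1)$ choices of $I$. The columns of $\mathcal O$ indexed by $I$ range over a compact Stiefel manifold of dimension $kr-r(r+1)/2$. So there are $O(K^{kr-r(r+1)/2})$ choices of $(x_i')_{i\in I}$.

Each choice determines $E$. By $(*)$ and (13), there are then $O(K^{2r\lceil k/t\rceil})$ choices for all the $y_l'$ up to $O(1/K)$. Finally, (11) and (F2), applied to $\Phi_\emptyset$, leave $O(1)$ choices for $x'$. The total exponent of $K$ is at most
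$$r\Big(k-\frac t4+2\Big\lceil\frac kt\Big\rceil\Big)\le r\Big(k-\frac t8+2\Big)\le r(k-10).$$

Summing over $0\le r\le k$ proves (7). ∎

## 7. Higher derivatives

For larger $k$ we replace the Hessian by the Taylor coefficient of order $m$. We first need a sublevel set estimate that is uniform in the lower-order terms. Its proof is a transfinite diameter argument; compare the formulas for polynomial preimages in [3, 6].

**Lemma 8.** *Let $s,h\ge1$, and let $F:\mathbb C^s\to\mathbb C^u$ be a polynomial map of degree $h$. Suppose that its homogeneous part $G$ of degree $h$ satisfies $|G(Y)|\ge\sigma|Y|^h$ on $\mathbb C^s$, with $\sigma>0$. Then, for $\eta>0$, the set $E=\{Y\in[-1,1]^s:|F(Y)|\le\eta\}$ satisfies*
$$|E|\ll_{s,u,h}(\eta/\sigma)^{s/(h+1)}.$$

**Proof.** *Reduction to $u=s$.* By (F1), the set $\{G(Y)/|G(Y)|:|Y|=1\}$ is covered by $O(\epsilon^{1-2s})$ balls of radius $\epsilon$ centred at unit vectors. Choose $\mathcal L$ uniformly from the unit ball of $\operatorname{Hom}(\mathbb C^u,\mathbb C^s)$. For a given unit vector $w$, the probability that $|\mathcal Lw|\le2\epsilon$ is $O(\epsilon^{2s})$. So, for some $\epsilon=\epsilon(s,u,h)>0$, there is such an $\mathcal L$ with $|\mathcal LG|\ge\epsilon|G|$. Replace $F$ by $\mathcal LF$ and $\sigma$ by $\epsilon\sigma$. Put $\varrho=(\eta/\sigma)^{1/h}$.

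*Polynomials that are small on $E$.* The components of $G$ form a homogeneous system of parameters. Hence $\mathbb C[Y]$ is a graded free module of finite rank over $\mathbb C[G_1,\dots,G_s]$. Let $\chi(z,w)$ be the characteristic polynomial of multiplication by $Y_i$, where $w$ stands for $G$. Its roots in $z$ are the $i$-th coordinates of the points of $G^{-1}(w)$. They have modulus at most $\varrho$ when $|w|\le\eta$.

Let $c_a(z,w)$ be the remainder of $z^a$ on division by $\chi$. It is homogeneous of degree $a$ when $w$ has weight $h$. By Cayley–Hamilton, $c_a(Y_i,G(Y))=Y_i^a$. Therefore $c_a(Y_i,F(Y))$ equals $Y_i^a$ plus terms of lower total degree. For $|w|\le\eta$,
$$c_a(z,w)=\frac1{2\pi i}\oint_{|\xi|=2\varrho}\frac{\xi^a}{\chi(\xi,w)}\,\frac{\chi(\xi,w)-\chi(z,w)}{\xi-z}\,d\xi .$$
Taking products over the coordinates, we obtain for every multi-index $\alpha$ a polynomial
$$Y^\alpha+\text{terms of lower total degree}$$
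that is bounded on $E$ by $C(2\varrho)^{|\alpha|}$. Here $C$ may depend on $F$ and $\eta$, but not on $\alpha$.

Let $N_n=\binom{n+s}s$. Let $\mathcal V_n$ be the supremum, over $N_n$-tuples of points of $E$, of the absolute value of the determinant formed by the monomials of degree at most $n$. Since $\sum_{|\alpha|\le n}\alpha_i=nN_n/(s+1)$, row operations give
$$\mathcal V_n\le N_n!\,C^{N_n}(2\varrho)^{snN_n/(s+1)}.\tag{14}$$

*A lower bound.* Assume $|E|>0$, and put $E_s=E$. Given $E_i\subset[-1,1]^i$ and $r_i>0$, let $E_{i-1}$ be the set of points of $[-1,1]^{i-1}$ over which the fibre of $E_i$ has measure at least $r_i$. By dyadic pigeonholing, we can choose $r_i$ so that $r_i|E_{i-1}|\gg|E_i|/\log(2+1/|E_i|)$. Hence
$$r_1\cdots r_s\gg|E|^{1+1/h}.$$

Order the monomials lexicographically, with $Y_s>\dots>Y_1$. By Pólya's inequality, a monic polynomial of degree $a$ in one variable has modulus at least $(r/5)^a$ somewhere on any real set of measure at least $r$. By induction on the number of variables, a polynomial with leading term $Y^\alpha$ has modulus at least $\prod_i(r_i/5)^{\alpha_i}$ somewhere on $E$.

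List the monomials of degree at most $n$ in increasing order, and choose the points one at a time. The ratio of two successive determinants, as a function of the new point, is such a polynomial. Therefore
$$\mathcal V_n\ge(5^{-s}r_1\cdots r_s)^{nN_n/(s+1)}.$$
Comparing with (14) and letting $n\to\infty$ gives $r_1\cdots r_s\le(10\varrho)^s$. The lemma follows. ∎

Now fix $m\ge2$ and $v$. Let $\mathcal H_j$ be the space of real forms of degree $j$ in $z\in\mathbb R^v$, and put
$$N=\dim\mathcal H_{2m-2}=\binom{v+2m-3}{2m-2}.$$
For $\nu\in\mathcal H_{2m}^*$ and a complex quadratic form $Y$, let $\nu[Y]$ be the functional $Y'\mapsto\nu(Y^{m-1}Y')$ on $\mathcal H_2$. Define $\operatorname{rk}_K\nu$ to be the largest dimension of a real subspace $V\subset\mathcal H_2$ such that
$$|\nu[Y]|\ge K^{-1}|Y|^{m-1}\qquad\text{for all }Y\in V_{\mathbb C}.$$

The next lemma says that there are few functionals of low rank. It is analogous to the bounds for the number of biased polynomials over finite fields in [13].

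**Lemma 9.** *The elements $\nu$ of a fixed bounded set with $\operatorname{rk}_K\nu\le s$ are covered by $O(K^{3sN})$ balls of radius $1/K$.*

**Proof.** If $s\ge\dim\mathcal H_2$, this is trivial, because then $\dim\mathcal H_{2m}\le sN$. So assume $s<\dim\mathcal H_2$.

For a subspace $\mathcal T\subset(\mathcal H_{2m-2})_{\mathbb C}$, let $W(\mathcal T)$ be the algebraic cone $\{Y\in(\mathcal H_2)_{\mathbb C}:Y^{m-1}\in\mathcal T\}$. The condition that $W(\mathcal T)$ meets a complex $(s+1)$-plane nontrivially is Zariski closed in $\mathcal T$ and in the plane.

By the Noetherian property, there is a finite family $\mathcal F$ of real $(s+1)$-planes with the following property. If $W(\mathcal T)$ meets $V_{\mathbb C}$ nontrivially for every $V\in\mathcal F$, then it does so for every real $(s+1)$-plane $V$. By Zariski density, it then meets every complex $(s+1)$-plane nontrivially, and so it has codimension at most $s$.

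Choose arbitrary unit vectors $Y_V\in V_{\mathbb C}$ for $V\in\mathcal F$, and let $\mathcal T$ be the span of the $Y_V^{m-1}$. We claim that
$$\mathcal N=\{\nu:\nu[Y_V]=0\text{ for all }V\in\mathcal F\}\quad\text{has dimension at most }sN.\tag{15}$$

Write $Y=\sum_{|\beta|=2}Y_\beta z^\beta$, and fix a monomial order in the variables $Y_\beta$. The initial ideal of the ideal of $W(\mathcal T)$ is a monomial ideal of height at most $s$. So it is contained in an ideal generated by variables $Y_\beta$, $\beta\in\mathcal B$, where $|\mathcal B|\le s$.

For $0\ne\nu\in\mathcal N$, the nonzero polynomial $\nu(Y^m)$ vanishes on $W(\mathcal T)$. Its leading monomial therefore contains some $Y_\beta$ with $\beta\in\mathcal B$. The coefficient of $Y_{\beta_1}\cdots Y_{\beta_m}$ in $\nu(Y^m)$ is a positive multiple of $\nu(z^{\beta_1+\dots+\beta_m})$. Hence $\nu$ does not vanish on $\sum_{\beta\in\mathcal B}z^\beta\mathcal H_{2m-2}$. This space has dimension at most $sN$, which proves (15).

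Some subfamily $\mathcal F_0$, with $|\mathcal F_0|\le N$, already spans $\mathcal T$. The linear map $\nu\mapsto(\nu[Y_V])_{V\in\mathcal F_0}$ has kernel $\mathcal N$. So it is bounded below on a subspace of codimension at most $sN$. This remains true, uniformly, for nearby choices of $(Y_V)$. By compactness, finitely many such neighbourhoods cover all choices.

Now let $\operatorname{rk}_K\nu\le s$. Then we can choose the $Y_V$ so that $|\nu[Y_V]|\le1/K$ for all $V\in\mathcal F$. There are $O(1)$ possibilities for the neighbourhood containing this choice. Up to unimodular scalars and errors $O(1/K)$, there are $O(K^{2sN})$ possibilities for $(Y_V)_{V\in\mathcal F_0}$, since $\mathbb P^s(\mathbb C)$ has real dimension $2s$. For each of these, the possible $\nu$ are covered by $O(K^{sN})$ balls of radius $1/K$. ∎

**Proposition 10.** *Let $m\ge2$, $6\le v\le d/3$ and $b=\lceil d/v\rceil$. If $k\ge3$ and $kv\le\binom{v+2m-1}{2m}$, then $\mathbf M(k,\,8m^2bN+1)$ holds.*

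**Proof.** The Alexander–Hirschowitz theorem [1] has no exceptional cases for forms of degree at least $4$ in at least $6$ variables. Since $kv\le\dim\mathcal H_{2m}$, it says that
$$\mathcal H_{2m}\to(\mathbb R^v)^k,\qquad G\mapsto(\nabla G(z_l))_{l\le k}\tag{16}$$
is surjective for generic $z_1,\dots,z_k$. Let $P$ be a maximal minor of (16) that is not identically zero, and let $(y_l^0)$ be good.

A generic linear map $\pi$ satisfies $P(\pi\hat y_1^0,\dots,\pi\hat y_k^0)\ne0$. Choose surjective maps $\pi_1,\dots,\pi_b$ with this property and with trivial common kernel.

Put $\rho=K^{-4mbN}$, so that $\delta=\rho^m$. By covering, it suffices to prove (7) for balls $B$ of radius $\rho$. Put
$$\zeta_l=\big(\lambda_lq_*(y_l)^{1/2-m}\big)^{1/(2m)}\hat y_l,$$
and define $\zeta_l'$ likewise. These are again local coordinates. Define $\nu_i\in\mathcal H_{2m}^*$ by
$$\nu_i(G)=\sum_l\big(G(\pi_i\zeta_l)-G(\pi_i\zeta_l')\big),\qquad1\le i\le b.$$
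The Taylor term of degree $m$ of $\phi_{x,x'}$ at $q_*$, evaluated at the quadratic form $Y\circ\pi_i$, is $\binom{1/2}m\nu_i(Y^m)$. Put
$$s=s(x')=\max_i\operatorname{rk}_K\nu_i.$$

*The count.* Surjectivity of (16) is unaffected by rescaling the $z_l$. So a vector in the kernel of the differential of $x'\mapsto(\nu_1,\dots,\nu_b)$ at $x^0$ has $\pi_i\dot\zeta_l'=0$ for all $i$ and $l$. It is therefore zero. By (F2) and Lemma 9, the number of tuples $x'$ with a given $s$ is $O(K^{3sbN})$.

*The decay.* Suppose $s\ge1$. Choose $i$ with $\operatorname{rk}_K\nu_i=s$, and a subspace $V$ as in the definition of the rank. On $B$, the gradient $\nabla\phi_{x,x'}$ differs by $O(\rho^m)$ from its Taylor polynomial $\Gamma$ of degree $m-1$ at $q_*$. For $q_1\in B$ and $Y\in V$, define a functional on $\mathcal H_2$ by
$$F(Y):\ Y'\longmapsto\rho^{1-m}\big\langle\Gamma(q_1+\rho\,Y\circ\pi_i),\ Y'\circ\pi_i\big\rangle.$$
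Then $F$ is a polynomial map of degree $m-1$, with top homogeneous part $m\binom{1/2}m\nu_i[Y]$.

Suppose that $q_1+\rho\,Y\circ\pi_i$ lies in $B$ and that $|\nabla\phi_{x,x'}|\le\delta$ there. Then $|Y|\ll1$ and $|F(Y)|\ll\rho$. Apply Lemma 8 with $h=m-1$, $\sigma\asymp1/K$ and $\eta\asymp\rho$. By Fubini's theorem,
$$\mu_B(x,x')\ll(K\rho)^{s/m}\le K^{-3sbN}.$$
This also holds trivially for $s=0$. Multiplying by the count and summing over $s\le\dim\mathcal H_2$ proves (7). ∎

**Proof of Theorem 3.** Proposition 7 covers $d/3\le k\le\lfloor d/6\rfloor^2/16$. So assume $d^2\ll k\le\exp(d^{1/4})$. Put $v_0=\lfloor d/3\rfloor$ and
$$c(m,v)=\frac1v\binom{v+2m-1}{2m}=\frac{(v+1)\cdots(v+2m-1)}{(2m)!}.$$
Let $m\ge2$ be least with $c(m,v_0)\ge k$. Then let $v\le v_0$ be least with $c(m,v)\ge k$.

Since $c(j,v_0)\ge(v_0/(2j))^{2j-1}$, we have $m\le\lceil d^{1/4}/\log d\rceil$ for large $d$.

If $m=2$, then $v\gg k^{1/3}\gg d^{2/3}$. If $m\ge3$, the inequality $c(m,v)>c(m-1,v_0)$ gives
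$$v+2m\ge v_0^{1-2/(2m-1)}.$$
Thus $v\gg d^{3/5}$ in all cases, and $v\gg d$ when $m\ge\log d$. It follows that $v\ge6$ for large $d$, and that $m^4d/v^2\to0$ as $d\to\infty$, uniformly in $k$.

By the minimality of $v$,
$$k>c(m,v-1)=N\,\frac{v+2m-2}{2m(2m-1)}\ge\frac{Nv}{4m^2}.$$
Since $b\le2d/v$, for large $d$ we obtain
$$8m^2bN+1\le\frac{64m^4d}{v^2}\,k+1\le k-1.$$
Proposition 10 now gives $\mathbf M(k,k-1)$. ∎
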